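\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\LL}{\mathrm L}
\newcommand{\HH}{\mathrm H}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[K-closedness on the tridisc]{K-closedness and real interpolation\\ of Hardy spaces on the tridisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the couple $(\HH_1(\T^3),\HH_\infty(\T^3))$ is $\mathrm K$-closed in $(\LL_1,\LL_\infty)$. Thus P.~Jones's theorem on the real interpolation of Hardy spaces, which S.~Kislyakov and Q.~Xu extended to two variables, is true in three variables. For the exponents $(p,\infty)$ with $p>1$ the result holds, with a constant depending only on $p$, for matrix-valued functions with spectrum in any intersection of three half-spaces. The proof rests on a substitute for outer functions: a Cholesky-type factorization of a positive definite matrix with respect to three linear orders at once, obtained by a degree argument.
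\end{abstract}

\maketitle

\section{Description of the main results}\label{s:main}

Let $\HH_p(\T^n)$, $1\le p\le\infty$, be the Hardy space of the polydisc, that is, the space of functions in $\LL_p(\T^n)$ with spectrum in $\Z_+^n$. We study the following property of this scale. The statements come first, and earlier work is discussed in Section~\ref{s:history}.

\begin{definition}
Let $(X,Y)$ be a Banach couple, and let $X_0\subset X$ and $Y_0\subset Y$ be closed subspaces. The couple $(X_0,Y_0)$ is $\mathrm K$-closed in $(X,Y)$ with constant $c$ if, whenever $f\in X_0+Y_0$ is written as $f=x+y$ with $x\in X$ and $y\in Y$, it can also be written as $f=x_0+y_0$ with $x_0\in X_0$, $y_0\in Y_0$, $\|x_0\|_X\le c\|x\|_X$ and $\|y_0\|_Y\le c\|y\|_Y$.
\end{definition}

For the couple $(\HH_p,\HH_\infty)$ this means that an analytic function can be truncated at any level without losing analyticity, and with an error comparable to that of the ordinary truncation. This is known in one and two variables. The question for $n>2$ is recorded as an open problem in \cite[\S1]{KZ}, and specifically for $n=3$ in \cite[\S1]{Bor}. We solve it for the tridisc.

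\begin{theorem}\label{t:tridisc}
The couple $(\HH_p(\T^3),\HH_\infty(\T^3))$ is $\mathrm K$-closed in $(\LL_p(\T^3),\LL_\infty(\T^3))$ for every $1\le p<\infty$.
\end{theorem}

The proof is completed in Section~\ref{s:tridisc}. For a lattice $X\subset\LL_1(\T^3)$ let $X_A=X\cap\HH_1(\T^3)$ be the corresponding Hardy-type space.

\begin{corollary}\label{c:lattices}
On $\T^3$ we have
$$
(\HH_1,\HH_\infty)_{\theta,q}=[\LL_{p,q}]_A,\qquad 0<\theta<1,\quad \tfrac1p=1-\theta,\quad 1\le q\le\infty.
$$
Moreover, $(X_A,Y_A)$ is $\mathrm K$-closed in $(X,Y)$ for any two interpolation spaces $X$, $Y$ of the couple $(\LL_1(\T^3),\LL_\infty(\T^3))$.
\end{corollary}

Indeed, by Theorem~\ref{t:tridisc} the $\mathrm K$-functionals of $(\HH_1,\HH_\infty)$ and $(\LL_1,\LL_\infty)$ are equivalent on $\HH_1$, which gives the formula. If $f=x+y\in\HH_1$, then $K(t,f;\HH_1,\HH_\infty)\le cK(t,x;\LL_1,\LL_\infty)+cK(t,y;\LL_1,\LL_\infty)$. The $\mathrm K$-divisibility theorem \cite{BK} splits $f$ into two functions $x_0,y_0\in\HH_1$ whose $\mathrm K$-functionals are at most constant multiples of those of $x$ and $y$. Since $X$ and $Y$ are $\mathrm K$-monotone by Calder\'on's theorem \cite{BS}, this is the required decomposition.

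Away from the endpoint $p=1$, only the number of restrictions on the spectrum matters, and the functions need not be scalar. Let $M_k$ be the algebra of complex $k\times k$ matrices. We equip $\LL_p=\LL_p(\T^d;M_k)$ with the norm $\left(\int\tr|f|^p\right)^{1/p}$, and $\LL_\infty$ with the essential supremum of the operator norm. For $\Lambda\subset\Z^d$ we denote by $\LL_p^\Lambda$ the subspace of functions with spectrum in $\Lambda$.

\begin{theorem}\label{t:halfspaces}
Let $\Lambda$ be the set of integer points in an intersection of three closed affine half-spaces of $\R^d$, and let $1<p<\infty$. Then $(\LL_p^\Lambda,\LL_\infty^\Lambda)$ is $\mathrm K$-closed in $(\LL_p(\T^d;M_k),\LL_\infty(\T^d;M_k))$ with a constant depending only on $p$. For $p=2$ the constant is at most $46$.
\end{theorem}

Both theorems are derived from a statement about finite matrices, for which $\|\cdot\|_p$ denotes the Schatten norm.

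\begin{theorem}\label{t:matrix}
Let $I$ and $J$ be finite sets, let $x_j\colon I\to\R$ and $y_j\colon J\to\R$ be arbitrary functions, and let
$$
S=\{(a,a')\in I\times J\mid x_j(a)\ge y_j(a')\text{ for }j=1,2,3\}.
$$
If a matrix $f$ is supported on $S$ and $f=b+h$, then there is a matrix $F$ supported on $S$ such that
$$
\|F\|_\infty\le 23\|b\|_\infty,\qquad \|f-F\|_2\le 46\|h\|_2.
$$
\end{theorem}

Theorem~\ref{t:matrix} is proved in Section~\ref{s:matrix}. By convexity it reduces to an estimate with an arbitrary weight. In one variable such estimates come from outer functions with a prescribed modulus, which do not exist on the polydisc. The next result replaces them.

Suppose that a finite set $I$ carries three linear orders $<_1$, $<_2$, $<_3$. We say that a pair $(a,a')\in I\times I$ is \emph{of type $0$} if $a\ge_j a'$ for all $j$, and \emph{of type} $j\in\{1,2,3\}$ if $a<_j a'$ and $a>_i a'$ for both $i\ne j$. A matrix is of type $j$ if it is supported on the pairs of type $j$. We write $|X|^2=X^*X$, and $1$ stands for the identity matrix.

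\begin{theorem}\label{t:factor}
Every positive definite $I\times I$ matrix $w$ has the form
\begin{equation}\label{e:factor}
w=|W_0+W_1+W_2+W_3|^2-|W_1|^2-|W_2|^2-|W_3|^2,
\end{equation}
where $W_j$ is of type $j$ and $W_0$ has positive diagonal entries. If $w\ge1$, then in every such representation
\begin{equation}\label{e:small}
\|W_0-1\|_2^2\le\tr(w-1),\qquad \log\det\left(1+|W_j|^2\right)\le\tr(w-1)
\end{equation}
for $j=1,2,3$.
\end{theorem}

If the three orders coincide, \eqref{e:factor} is the Cholesky factorization. If the first order is opposite to the other two and $w$ has unit diagonal, it is the decomposition $w=1+W_1+W_1^*$ into triangular parts. In general \eqref{e:factor} is a quadratic system with exactly as many real unknowns as equations, because three orders always produce a majority. We solve it in Section~\ref{s:factor} with the help of the Brouwer degree.

\section{Historical remarks}\label{s:history}

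For a survey of the subject see \cite{Kis99}. The $\mathrm K$-functional of $(\HH_1(\T),\HH_\infty(\T))$ was found by P.~Jones \cite{Jones} by means of special solutions of the $\bar\partial$-equation. G.~Pisier \cite{Pisier} gave an elementary proof, put forward the notion of $\mathrm K$-closedness, and established it for triangular matrices. His result corresponds to Theorem~\ref{t:matrix} with one inequality in place of three. J.~Bourgain \cite{Bou92} related $\mathrm K$-closedness to the Calder\'on--Zygmund decomposition.

In one variable the theory has been developed for general lattices. N.~Kalton \cite{Kalton} characterized the stability of complex interpolation in terms of $\mathrm{BMO}$-regularity. The corresponding question for $\mathrm K$-closedness is the subject of D.~Rutsky's paper \cite{Rut14}, which was the starting point of the present work. The criterion proposed there was later corrected in \cite{Rut18}, where a weak form of $\mathrm{BMO}$-regularity was shown to be the right condition. We use no results of these two papers, but we follow them and \cite{Kis02} in obtaining analytic decompositions from a topological existence theorem.

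On the polydisc, finite exponents are accessible by real-variable methods; see, for example, \cite{JT}. Q.~Xu \cite{Xu} proved $\mathrm K$-closedness for finite exponents in every dimension. We need the following case of his theorem, and only for $p=1$ in Theorem~\ref{t:tridisc}.

\begin{theorem}[\cite{Xu}]\label{t:xu}
The couple $(\HH_1(\T^n),\HH_q(\T^n))$ is $\mathrm K$-closed in $(\LL_1(\T^n),\LL_q(\T^n))$ for all $n$ and $1<q<\infty$.
\end{theorem}

The endpoint $\HH_\infty$ was reached for $n=2$ by S.~Kislyakov and Q.~Xu \cite{KX}, and this is the closest predecessor of Theorem~\ref{t:tridisc}. Weighted versions were given by V.~Borovitskiy \cite{Bor}, and S.~Kislyakov and I.~Zlotnikov \cite{KZ} found an abstract version for the intersection of two modules. These proofs pass to the annihilators and treat one restriction on the spectrum by a weak type estimate and the other by an analytic cut-off function. This leaves no tool for a third restriction. Our argument treats the three restrictions simultaneously.

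The new ingredients are Theorem~\ref{t:factor} and its use through identity \eqref{e:energy} below. The other devices are borrowed. Trading uniform estimates for weighted $\LL_2$ estimates is customary in the study of the disc algebra (see \cite{Bou84}, \cite{Kis99}). Cholesky factors have served as outer functions since W.~Arveson's work \cite{Arv}. Transference by finite Toeplitz matrices is standard (see \cite{NR}). Finally, Proposition~\ref{p:glue} is a variant of T.~Wolff's theorem \cite{Wolff}, whose analogue for $\mathrm K$-closedness is due to Kislyakov and Xu \cite{KX}; we include a proof for completeness.

\section{Preparations}\label{s:prep}

For matrices we write $\langle X,Y\rangle=\tr Y^*X$ and $\re X=\frac12(X+X^*)$. The topology we need is contained in the following standard fact.

\begin{lemma}\label{l:degree}
Let $\mathcal U$ and $\mathcal V$ be open subsets of real vector spaces of the same finite dimension, with $\mathcal V$ convex. Let $Q\colon\mathcal U\to\mathcal V$ be a smooth map under which compact sets have compact preimages. If some $v_0\in\mathcal V$ has exactly one preimage, and the derivative of $Q$ is invertible there, then $Q(\mathcal U)=\mathcal V$.
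\end{lemma}

Indeed, for $v\in\mathcal V$ the preimage of the segment $[v_0,v]$ lies in a bounded open set $\mathcal O$ with $\overline{\mathcal O}\subset\mathcal U$. The segment misses $Q(\partial\mathcal O)$, so the Brouwer degree satisfies $\deg(Q,\mathcal O,v)=\deg(Q,\mathcal O,v_0)=\pm1$; see \cite[Chapter~1]{Dei}.

\begin{lemma}\label{l:det}
The following inequalities hold for square matrices.
\begin{enumerate}
\item $|\det X|\ge\det\re X$ if $\re X>0$.
\item $\det\frac{X+Y}2\ge(\det X\det Y)^{1/2}$ if $X,Y>0$.
\item $\det(1+X+Y)\le\det(1+X)\det(1+Y)$ if $X,Y\ge0$.
\end{enumerate}
\end{lemma}

These are classical. A congruence reduces (1), the Ostrowski--Taussky inequality, to the case $\re X=1$, and (2) to the case $X=1$. Both are then seen from the eigenvalues. For (3), note that
$$
\det(1+X+Y)=\det(1+X)\det\left(1+Y^{1/2}(1+X)^{-1}Y^{1/2}\right).
$$

Given a linear order on $I$, we call a matrix \emph{triangular} if it is supported on the pairs $(a,a')$ with $a\ge a'$. The next lemma is the matrix form of the usual cut-off by an outer function.

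\begin{lemma}\label{l:cutoff}
For every $I\times I$ matrix $U$ and every linear order on $I$ there is a triangular matrix $\Theta$ such that $\|\Theta\|_\infty\le1$, $\|\Theta^*U\|_\infty\le1$ and
$$
\|1-\Theta\|_2^2+\|\Theta^*U\|_2^2\le\log\det\left(1+|U|^2\right).
$$
\end{lemma}

To see this, write $1+UU^*=C^*C$, where $C$ is triangular with positive diagonal, and put $\Theta=C^{-1}$. Then $\Theta^*\Theta+\Theta^*UU^*\Theta=1$, which gives the first two estimates. If $\theta_a>0$ are the diagonal entries of $\Theta$, the same identity gives
\begin{align*}
\|1-\Theta\|_2^2+\|\Theta^*U\|_2^2&=2\sum_a(1-\theta_a)\\
&\le-2\sum_a\log\theta_a=\log\det(1+UU^*),
\end{align*}
and $\det(1+UU^*)=\det(1+U^*U)$.

\begin{lemma}\label{l:separation}
Let $E$ be a linear space of $I\times J$ matrices, let $f\in E$, and let $\alpha,\beta\ge0$. Suppose that for every $I\times I$ matrix $\mu\ge0$ there is some $F\in E$ with
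$$
\|f-F\|_2^2+\tr F^*\mu F\le\alpha+\beta\tr\mu.
$$
Then there is some $F\in E$ with $\|f-F\|_2^2\le\alpha$ and $\|F\|_\infty^2\le\beta$.
\end{lemma}

Consider the set of pairs $(r,X)$, with $r$ real and $X$ Hermitian, such that $r\ge\|f-F\|_2^2$ and $X\ge FF^*$ for some $F\in E$. It is closed and convex. If it does not contain the pair $(\alpha,\beta\cdot1)$, then the separation theorem provides a real $t$ and a Hermitian $\mu$ such that
$$
tr+\tr\mu X>t\alpha+\beta\tr\mu
$$
on this set. Since $r$ and $X$ may be increased at will, $t\ge0$ and $\mu\ge0$. The choice $F=0$, $X=0$ shows that $t\ne0$. The matrix $\mu/t$ then violates the hypothesis, and the lemma follows.

\section{Proof of Theorem~\ref{t:factor}}\label{s:factor}

Let $N$ be the cardinality of $I$. Let $\mathcal M$ be the real vector space of all matrices $W=W_0+W_1+W_2+W_3$ with real diagonal, where $W_j$ is of type $j$. The summands have disjoint supports, so they are determined by $W$. If $a\ne a'$, then exactly one of the pairs $(a,a')$ and $(a',a)$ has a type, namely the one whose first element is the larger in at least two of the orders. Therefore
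\begin{equation}\label{e:linear}
W\mapsto W+W^*
\end{equation}
is a linear bijection of $\mathcal M$ onto the space of Hermitian matrices. Put
$$
Q(W)=|W|^2-|W_1|^2-|W_2|^2-|W_3|^2.
$$
Let $\mathcal V$ be the cone of positive definite matrices, and let $\mathcal U$ be the open set of all $W\in\mathcal M$ that have positive diagonal and satisfy $Q(W)\in\mathcal V$. We have to show that $Q(\mathcal U)=\mathcal V$.

We begin with two a priori estimates. Let $W\in\mathcal U$ and $w=Q(W)$. Denote the diagonal entries of $W$ by $d_a$, and put $D=\prod_a d_a$. Since the supports of the $W_j$ are disjoint,
\begin{equation}\label{e:trace}
\sum_a d_a^2\le\|W_0\|_2^2=\tr w.
\end{equation}
We claim that also
\begin{equation}\label{e:det}
\det\left(w+|W_j|^2\right)\le D^2,\qquad j=1,2,3.
\end{equation}
By symmetry we may take $j=3$. Put
$$
X=W_0+W_3,\qquad Z_1=X+W_2,\qquad Z_2=X+W_1.
$$
The matrices $X$ and $Z_1$ are triangular for the first order, $Z_2$ is triangular for the second, and all three have the diagonal $(d_a)$. Hence each of them has determinant $D$. Expanding the products, we find that
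$$
2\re Z_1^*Z_2=|X+W_1+W_2|^2+|X|^2-|W_1|^2-|W_2|^2=w+|W_3|^2+|X|^2.
$$
By parts (1) and (2) of Lemma~\ref{l:det},
$$
D^2=|\det Z_1^*Z_2|\ge\det\frac{\left(w+|W_3|^2\right)+|X|^2}2\ge\det\left(w+|W_3|^2\right)^{1/2}D,
$$
which proves \eqref{e:det}.

Suppose now that $w\ge1$, and let $m=\tr(w-1)$. By \eqref{e:det} and \eqref{e:trace},
$$
0\le\log\det\left(1+|W_j|^2\right)\le\log D^2\le\sum_a\left(d_a^2-1\right)\le m.
$$
In particular $\sum_a(d_a-1)\ge\log D\ge0$, and so
$$
\|W_0-1\|_2^2=\tr w-2\sum_a d_a+N=m-2\sum_a(d_a-1)\le m.
$$
This proves \eqref{e:small}.

It remains to check the hypotheses of Lemma~\ref{l:degree}. By \eqref{e:small}, the only $W\in\mathcal U$ with $Q(W)=1$ is $W=1$. The derivative of $Q$ at this point is the bijection \eqref{e:linear}. Next, let $\mathcal K\subset\mathcal V$ be compact, so that $c\le w\le C$ on $\mathcal K$ with some constants $c,C>0$. If $W\in\mathcal U$ and $Q(W)\in\mathcal K$, then \eqref{e:trace} bounds $W_0$, and hence all $d_a$ and $D$, from above. By \eqref{e:det},
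$$
c^{N-1}\left(c+\|W_j\|_\infty^2\right)\le D^2,\qquad j=1,2,3.
$$
This bounds $W_1$, $W_2$, $W_3$ from above. It also bounds $D$, and hence every $d_a$, away from zero. Thus the preimage of $\mathcal K$ in $\mathcal U$ is a closed and bounded subset of $\mathcal M$. Lemma~\ref{l:degree} applies, and Theorem~\ref{t:factor} is proved.

\section{Proof of Theorem~\ref{t:matrix}}\label{s:matrix}

If $b=0$ we take $F=0$, so we may assume that $\|b\|_\infty=1$. Let $\varepsilon=\|h\|_2$. The decomposition $f=b+h$ will only be used through the inequality
\begin{equation}\label{e:holder}
\|Xf\|_2\le\|X\|_2+\varepsilon\|X\|_\infty.
\end{equation}
Let $E$ be the space of matrices supported on $S$, and let $P$ be the orthogonal projection onto $E$. Fix an $I\times I$ matrix $\mu\ge0$, and put
$$
m=\tr\mu,\qquad s=\sqrt m+2\varepsilon.
$$
We will find some $F\in E$ such that
\begin{equation}\label{e:goal}
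\|f-F\|_2^2+\tr F^*\mu F\le256s^2\le512m+2048\varepsilon^2.
\end{equation}
Since $512<23^2$ and $2048<46^2$, the theorem will then follow from Lemma~\ref{l:separation}.

\subsection*{The choice of $F$}
For $j=1,2,3$ choose a linear order $<_j$ on $I$ for which $x_j$ is nondecreasing, and let $S_j=\{(a,a')\mid x_j(a)\ge y_j(a')\}$. Thus $S=S_1\cap S_2\cap S_3$. The matrices supported on $S_j$ form a space invariant under left multiplication by matrices that are triangular for $<_j$.

Apply Theorem~\ref{t:factor} to $w=1+\mu$, and let $W=W_0+W_1+W_2+W_3$. The matrix $W_0$ is triangular for all three orders, and $W_j$ is triangular for the two orders other than $<_j$. Consequently, for $F\in E$,
\begin{equation}\label{e:support}
W_0F\in E,\qquad W_jF\text{ is supported on }\bigcap_{i\ne j}S_i\quad(j=1,2,3).
\end{equation}
Hence the three matrices $W_jF-P(W_jF)$ have pairwise disjoint supports, and their sum is $WF-P(WF)$. By the Pythagorean theorem,
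$$
\|WF\|_2^2-\|P(WF)\|_2^2=\sum_{j=1}^3\left(\|W_jF\|_2^2-\|P(W_jF)\|_2^2\right).
$$
In view of \eqref{e:factor}, this means that
\begin{equation}\label{e:energy}
\|P(WF)\|_2^2=\tr F^*wF+\sum_{j=1}^3\|P(W_jF)\|_2^2,\qquad F\in E.
\end{equation}
In particular, the operator $F\mapsto P(WF)$ is injective on the finite-dimensional space $E$. We define $F\in E$ by the equation
$$
P(WF)=f.
$$

Put $U_0=W_0-1$ and $U_j=W_j$ for $j=1,2,3$, and let $g_j=P(U_jF)$ for $0\le j\le3$. Then $f-F=g_0+g_1+g_2+g_3$. Define $A\ge0$ by
$$
A^2=\|f-F\|_2^2+\tr F^*\mu F+\sum_{j=1}^3\|g_j\|_2^2.
$$
It suffices to prove that $A\le16s$. By \eqref{e:energy},
\begin{equation}\label{e:A}
A^2=\|f-F\|_2^2+\|f\|_2^2-\|F\|_2^2=2\re\langle f-F,f\rangle=2\re\sum_{j=0}^3\langle g_j,f\rangle.
\end{equation}

\subsection*{Cutting off the factors}
The matrices $U_j$ may be very large, but by \eqref{e:small} they satisfy
\begin{equation}\label{e:Usmall}
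\log\det\left(1+|U_j|^2\right)\le m,\qquad0\le j\le3.
\end{equation}
Each of them violates at most one of the three orders, so each can be cut off separately. Let $\Theta_j$ be given by Lemma~\ref{l:cutoff} for $U_j$ and the order $<_j$ (for $j=0$ take any order), and put $B_j=\Theta_j^*U_j$. Then
\begin{equation}\label{e:theta}
\|\Theta_j\|_\infty\le1,\quad\|B_j\|_\infty\le1,\quad\|1-\Theta_j\|_2\le\sqrt m,\quad\|B_j\|_2\le\sqrt m.
\end{equation}

For $j=1,2,3$ the matrix $\Theta_jf$ is supported on $S_j$, whereas $U_jF-g_j$ vanishes on $S_j$ by \eqref{e:support}. For $j=0$ we have $U_0F=g_0$. So in all four cases $\langle g_j,\Theta_jf\rangle=\langle U_jF,\Theta_jf\rangle=\langle B_jF,f\rangle$, and therefore
$$
\langle g_j,f\rangle=\langle g_j,(1-\Theta_j)f\rangle-\langle f-F,B_j^*f\rangle+\langle B_jf,f\rangle.
$$
By \eqref{e:holder} and \eqref{e:theta}, both $\|(1-\Theta_j)f\|_2$ and $\|B_j^*f\|_2$ are at most $s$. Also $\|g_0\|_2\le\|f-F\|_2+\sum_{j=1}^3\|g_j\|_2$. With $B=B_0+B_1+B_2+B_3$, we obtain from \eqref{e:A} and the Cauchy--Schwarz inequality that
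\begin{equation}\label{e:A2}
\begin{split}
A^2&\le2s\Big(5\|f-F\|_2+2\sum_{j=1}^3\|g_j\|_2\Big)+2\re\langle Bf,f\rangle\\
&\le2\sqrt{37}\,sA+2\re\langle Bf,f\rangle.
\end{split}
\end{equation}

\subsection*{The real part of $B$}
We claim that the positive part $\nu$ of the Hermitian matrix $2\re B$ satisfies
\begin{equation}\label{e:nu}
\tr\nu\le45m.
\end{equation}
Let $U=W-1=U_0+U_1+U_2+U_3$. Equation \eqref{e:factor} says that
\begin{equation}\label{e:reU}
2\re U=\mu-|U|^2+\sum_{j=1}^3|U_j|^2\le\mu+\sum_{j=1}^3|U_j|^2.
\end{equation}
To compare $B$ with $U$ we use the positive contraction
$$
R=\Big(1+\sum_{j=0}^3|U_j|^2\Big)^{-1/2}.
$$
By \eqref{e:Usmall} and part (3) of Lemma~\ref{l:det}, $\log\det R^{-2}\le4m$. Since $1-t\le-\log t$, it follows that
\begin{equation}\label{e:R}
\|1-R\|_1\le2m,\qquad\sum_{j=0}^3\|U_jR\|_2^2=\tr\left(1-R^2\right)\le4m.
\end{equation}
Now
$$
B-RUR=(1-R)B+RB(1-R)+\sum_{j=0}^3R\left(\Theta_j^*-1\right)U_jR.
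$$
As $\|B\|_\infty\le4$, each of the first two terms has trace norm at most $8m$. By \eqref{e:theta} and \eqref{e:R}, the trace norm of the last sum is at most
$$
\Big(\sum_{j=0}^3\|1-\Theta_j\|_2^2\Big)^{1/2}\Big(\sum_{j=0}^3\|U_jR\|_2^2\Big)^{1/2}\le4m.
$$
Thus $\|B-RUR\|_1\le20m$. On the other hand, by \eqref{e:reU} and \eqref{e:R} the matrix $2\re RUR$ is majorized by the positive semidefinite matrix $R\mu R+\sum_{j=1}^3|U_jR|^2$, whose trace is at most $5m$. Hence $\tr(e\cdot2\re B)\le40m+5m$ for every orthogonal projection $e$, which proves \eqref{e:nu}.

Since $\|\nu\|_\infty\le8$, inequalities \eqref{e:holder} and \eqref{e:nu} give
$$
2\re\langle Bf,f\rangle\le\big\|\nu^{1/2}f\big\|_2^2\le\big(\sqrt{45m}+\sqrt8\,\varepsilon\big)^2\le45s^2.
$$
By \eqref{e:A2} we get $A^2\le2\sqrt{37}\,sA+45s^2$, so $A\le(\sqrt{37}+\sqrt{82})s\le16s$. This establishes \eqref{e:goal}, and with it Theorem~\ref{t:matrix}.

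\section{Proof of Theorems~\ref{t:tridisc} and~\ref{t:halfspaces}}\label{s:tridisc}

Let $\Lambda=\{\xi\in\Z^d\mid\ell_j(\xi)\ge c_j\text{ for }j=1,2,3\}$, where the $\ell_j$ are real linear forms. For $u\in\LL_1(\T^d;M_k)$ consider the block Toeplitz matrix
$$
T_Nu=\big(\widehat u(a-a')\big)_{a,a'\in\{1,\dots,N\}^d}.
$$
For a block matrix $X$ of the same size put
$$
(\Phi_NX)(z)=N^{-d}\sum_{a,a'}X_{aa'}z^{a-a'}.
$$
The matrix $T_Nu$ is a compression of the operator of multiplication by $u$. Also $(\Phi_NX)(z)=V(z)^*XV(z)$, where the block column $V(z)=N^{-d/2}(z^{-a}\cdot1)_a$ is an isometry. So both maps are contractions for the norms $\|\cdot\|_\infty$. They are adjoint to each other if the trace on block matrices is multiplied by $N^{-d}$. By duality and interpolation,
\begin{equation}\label{e:transfer}
\|T_Nu\|_p\le N^{d/p}\|u\|_p,\qquad\|\Phi_NX\|_p\le N^{-d/p}\|X\|_p
\end{equation}
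for $1\le p\le\infty$. The function $\Phi_NT_Nu$ is a Fej\'er mean of $u$. Finally, the three inequalities $\ell_j(a)\ge\ell_j(a')+c_j$ on the block indices define a set $S$ as in Theorem~\ref{t:matrix}. The map $T_N$ takes functions with spectrum in $\Lambda$ to matrices supported on $S$, and $\Phi_N$ takes such matrices to functions with spectrum in $\Lambda$.

Let $f\in\LL_2^\Lambda$ and $f=b+h$ with $b\in\LL_\infty$. Theorem~\ref{t:matrix}, applied to $T_Nf=T_Nb+T_Nh$, gives a matrix $F_N$. By \eqref{e:transfer} the function $G_N=\Phi_NF_N\in\LL_\infty^\Lambda$ satisfies
$$
\|G_N\|_\infty\le23\|b\|_\infty,\qquad\|\Phi_NT_Nf-G_N\|_2\le46\|h\|_2.
$$
A weak limit point $G$ of the sequence $G_N$ in $\LL_2$ has spectrum in $\Lambda$ and satisfies $\|G\|_\infty\le23\|b\|_\infty$ and $\|f-G\|_2\le46\|h\|_2$. This proves Theorem~\ref{t:halfspaces} for $p=2$.

The other exponents are covered by the following statement, in which $\mathrm K$-closedness refers to the corresponding couples of $\LL_p$ spaces.

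\begin{proposition}\label{p:glue}
Suppose that $(\LL_2^\Lambda,\LL_\infty^\Lambda)$ is $\mathrm K$-closed. Let either $2<p<\infty$, or $1\le p<2$ and $(\LL_p^\Lambda,\LL_4^\Lambda)$ be $\mathrm K$-closed. Then $(\LL_p^\Lambda,\LL_\infty^\Lambda)$ is $\mathrm K$-closed, with a constant depending only on $p$ and on the constants in the hypotheses.
\end{proposition}

In the proof, the sign $\lesssim$ hides constants of this kind. For $\lambda>0$ we split $u=u^{>\lambda}+u^{\le\lambda}$, where at each point the first term keeps the singular values of $u$ that exceed $\lambda$. If $\|u-v\|_\infty\le\lambda$, then the ordered singular values of $u$ and $v$ differ by at most $\lambda$. Hence in this case, for $1\le q\le r<\infty$,
\begin{equation}\label{e:trunc}
\big\|u^{>2\lambda}\big\|_r\le2\|v\|_r,\qquad\|u\|_r^r\le2^r\|v\|_r^r+(2\lambda)^{r-q}\|u\|_q^q.
\end{equation}
Let $f\in\LL_p^\Lambda$ and $f=b+h$. Apart from trivial cases, we may assume that $\|b\|_\infty=1$ and $\delta=\|h\|_p^p>0$.

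Suppose that $p>2$. Then $\|h^{>1}\|_2^2\le\delta$ and $\|b+h^{\le1}\|_\infty\le2$. So there is some $G\in\LL_\infty^\Lambda$ with $\|G\|_\infty\lesssim1$ and $\|f-G\|_2^2\lesssim\delta$. Since $\|(f-G)-h\|_\infty\lesssim1$, inequality \eqref{e:trunc} gives $\|f-G\|_p^p\lesssim\delta$, as required.

Now let $p<2$. We first show that for all $u\in\LL_2^\Lambda$ and $\lambda>0$ there is some $G\in\LL_\infty^\Lambda$ with
\begin{equation}\label{e:wolff}
\|G\|_\infty\lesssim\lambda,\qquad\|u-G\|_p^p\lesssim\lambda^{p-2}\|u\|_2^2.
\end{equation}
Split $u$ at the level $\eta\lambda$, where $\eta>0$, and use the hypothesis for the exponents $(p,4)$. We get $u=v+u'$, with both spectra in $\Lambda$ and
$$
\|v\|_p^p\lesssim(\eta\lambda)^{p-2}\|u\|_2^2,\qquad\|u'\|_4^4\lesssim(\eta\lambda)^2\|u\|_2^2.
$$
Split $u'$ at the level $\lambda$ and use the hypothesis for $(2,\infty)$. We get $u'=G_0+u_1$, with both spectra in $\Lambda$, $\|G_0\|_\infty\lesssim\lambda$ and $\|u_1\|_2^2\lesssim\eta^2\|u\|_2^2$. Fix $\eta$ so small that $\|u_1\|_2^2\le\frac1{16}\|u\|_2^2$. Repeat the construction with $u_1$ and $\lambda/2$ in place of $u$ and $\lambda$, and so on. After $n$ repetitions the new bounded part has norm $\lesssim2^{-n}\lambda$, and the $p$th power of the norm of the new $\LL_p$ part is $\lesssim4^{-n}\lambda^{p-2}\|u\|_2^2$. Summation gives \eqref{e:wolff}.

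Return to $f$, and consider the finite quantity
$$
M=\inf_{G\in\LL_\infty^\Lambda}\max\left(\|G\|_\infty,\ \delta^{-1/p}\|f-G\|_p\right).
$$
We must show that $M\lesssim1$, and we may assume that $M\ge1$. Take $G\in\LL_\infty^\Lambda$ for which the maximum is at most $2M$, and let $F=f-G$. Then $\|F-h\|_\infty\le3M$, so $\|F^{>6M}\|_p^p\lesssim\delta$ by \eqref{e:trunc}. Also $\|F^{\le6M}\|_4^4\le(6M)^{4-p}\|F\|_p^p\lesssim M^4\delta$. The hypothesis for $(p,4)$ yields $F=F_1+F_2$, with both spectra in $\Lambda$ and
$$
\|F_1\|_p^p\lesssim\delta,\qquad\|F_2\|_4^4\lesssim M^4\delta.
$$
The function $g=h-F_1=F_2+(G-b)$ satisfies $\|g\|_p^p\lesssim\delta$, and then $\|g\|_4^4\lesssim M^4\delta$ by \eqref{e:trunc}. By H\"older's inequality,
$$
\|g\|_2^2\lesssim M^{2\gamma}\delta,\qquad\gamma=\frac{4-2p}{4-p}<1.
$$
Apply the hypothesis for $(2,\infty)$ to $f-F_1=b+g$. We get $f-F_1=G_1+u$, with both spectra in $\Lambda$, $\|G_1\|_\infty\lesssim1$ and $\|u\|_2^2\lesssim M^{2\gamma}\delta$. By \eqref{e:wolff} with $\lambda=M^\gamma$ there is some $G_2\in\LL_\infty^\Lambda$ with $\|G_2\|_\infty\lesssim M^\gamma$ and $\|u-G_2\|_p^p\lesssim M^{\gamma p}\delta$. Using $G_1+G_2$ in the definition of $M$, we see that $M\lesssim M^\gamma$. Hence $M\lesssim1$, and Proposition~\ref{p:glue} is proved.

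We can now finish both proofs. The projection $P$ onto the matrices supported on $S$ is a product of three triangular truncations. Each of them is bounded in the Schatten norm $\|\cdot\|_r$, $1<r<\infty$, by a constant depending only on $r$ (see \cite{GK}). By \eqref{e:transfer} the same is true of the operators $\Phi_NPT_N$ on $\LL_r$. On trigonometric polynomials these operators converge to the Fourier projection onto $\Lambda$, which is therefore bounded on $\LL_r$ as well. So $(\LL_p^\Lambda,\LL_4^\Lambda)$ is $\mathrm K$-closed for $1<p<2$, with a constant depending only on $p$, and Proposition~\ref{p:glue} gives Theorem~\ref{t:halfspaces}.

Theorem~\ref{t:tridisc} for $p>1$ is the case $d=3$, $k=1$, $\Lambda=\Z_+^3$. For $p=1$ it follows from the case $p=2$, Theorem~\ref{t:xu} with $q=4$, and Proposition~\ref{p:glue}.

\section{Concluding remarks}

Identity \eqref{e:energy} and the estimates that follow it make sense for any number $n$ of orders, if type $j$ means that only the $j$th order is violated. The restriction on the dimension enters through the bijection \eqref{e:linear}. With four orders, two of them may rank $a$ above $a'$ while the other two rank it below. Then neither $(a,a')$ nor $(a',a)$ has a type, and \eqref{e:factor} has fewer unknowns than equations. The method therefore stops at three variables.

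We do not know whether Theorem~\ref{t:halfspaces} holds for $p=1$ with a constant independent of $k$. By Proposition~\ref{p:glue} it would suffice to treat the exponents $(1,4)$. It would also be interesting to describe the couples of lattices on $\T^3$, beyond those of Corollary~\ref{c:lattices}, whose Hardy-type spaces are $\mathrm K$-closed, as was done in \cite{Rut18} for the circle.

\end{document}
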